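\documentclass{article}
\usepackage[a4paper,hmargin=1.2in,vmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Definition}{\sc Definition}[section]
\newtheorem{Theorem}[Definition]{\sc Theorem}
\newtheorem{Lemma}[Definition]{\sc Lemma}
\newtheorem{Proposition}[Definition]{\sc Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zn}{\Z/n\Z}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\RS}{\operatorname{RS}}

\title{On Explicit Cyclic Codes that Correct More Errors\\ than BCH Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a fixed rate, a primitive BCH code of length $n$ has minimum distance of order $n/\log n$. In 1974 Berlekamp and Justesen found better cyclic codes of rate below $1/2$, but the existence of infinitely many of them rested on an unproved statement about primes. In this paper the order $n/\log n$ is surpassed unconditionally, at every rate, over every finite field and at primitive lengths. Explicit cyclic codes with rate tending to $1$ and minimum distance at least $n/(\log_q n)^{0.976}$ are constructed, and they are decoded up to half of this bound in polynomial time. For rates below $1/2$ the exponent $0.82$ is obtained, also unconditionally. Whether cyclic codes are asymptotically good is not decided here.
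\end{abstract}

\section{Introduction}

A linear code is cyclic if it is invariant under the cyclic shift of its coordinates. It has been asked since the 1960s how large the minimum distance $d$ of a cyclic code can be when the field $\Fq$ and the rate are fixed and the length $n$ grows. The best known form of the question is whether $d$ can be linear in $n$; see \cite{MW06,EKL17} for its history.

The benchmark is set by the primitive BCH codes, of length $n=q^m-1$. They exist at all rates, they are explicit, they can be decoded efficiently, and their distance is of order $n/\log n$. The logarithm has a simple origin. The BCH bound asks for $d-1$ consecutive zeros, and each zero brings along its $m$ conjugates, so $dm$ cannot be much larger than $n$.

The problem considered here is whether this benchmark can be beaten by an unbounded factor without giving up any of the features just listed. The answer is affirmative. The conjugates are eliminated in many stages instead of all at once, and each stage works modulo a divisor of $n$ for which $-1$ is a power of $q$. An interval centred at the origin is its own negative, so in such a stage half of the conjugates cost nothing. When the stages have the right size, this saving is slightly larger than the loss incurred by adding a stage.

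\subsection{Related work}
Lin and Weldon \cite{LW67} showed that BCH codes are asymptotically bad. Berlekamp \cite{Ber72} proved that long primitive binary BCH codes of rate $R$ have $d\sim 2n\ln (1/R)/\log_2 n$. Berlekamp and Justesen \cite{BJ74} concatenated a quadratic residue code with a maximum distance separable code, and obtained binary cyclic codes of any rate below $1/2$ with distance of order $n/\sqrt{\log n}$. Their family is infinite only if $2$ has order $(p-1)/2$ modulo infinitely many primes $p$, a statement of the type of Artin's conjecture on primitive roots. Evra, Kowalski and Lubotzky \cite{EKL17} derived good cyclic codes from a conjectural uncertainty principle. Much recent work concerns rates close to $1/2$ with additional conditions on the dual code; for instance, self-dual cyclic codes with $d\geq n^{1-\epsilon}$ are given in \cite{SD26}. We know of no published unconditional family of cyclic codes of positive rate over a fixed field in which $d/(n/\log n)$ is unbounded.

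Several classical ideas are used below. Cyclic codes of composite length are generalized concatenated codes \cite{BZ74,Jen85}, and Proposition~\ref{prop:weight} is an iterated form of the distance bound for such codes. Selecting the exponents by the size of a product is the principle behind hyperbolic codes \cite{SH93,GH01}. Zero sets closed under negation go back to reversible codes \cite{Mas64}. The decoder is built on generalized minimum distance decoding \cite{For66}. The contribution of this paper is the choice of the stages, and the computation of the dimension which shows that this choice beats BCH codes.

\subsection{Overview of the results}
Write $H_t=1+\frac12+\dots+\frac1t$ and
$$c_0=\frac{H_{16}}{\ln 32}=0.97547\ldots$$

\begin{Theorem}\label{thm:main}
For every $c>c_0$ and $\epsilon>0$ there is an $r_0$ with the following property. Let $q$ be a prime power, let $m=2^rk$ with $r\geq r_0$ and $k\geq1$, and let $n=q^m-1$. Then there is an explicit cyclic code $C$ of length $n$ over $\Fq$ such that
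\begin{itemize}
\item $\dim C\geq(1-\epsilon)n$;
\item $d(C)\geq n/(2^{cr}k)$;
\item any pattern of fewer than $n/(2^{cr+1}k)$ errors can be corrected deterministically in time polynomial in $n$.
\end{itemize}
\end{Theorem}

For $k=1$ the distance is at least $n/m^c$, while the BCH bound gives the order $n/m$. Here ``explicit'' means that one can decide whether a given exponent belongs to the code in time polynomial in $\log n$.

Section~\ref{sec:bound} gives a lower bound for the weight of a word that depends on a sequence of divisors of $n$. Section~\ref{sec:preliminary} revisits BCH codes and the codes of \cite{BJ74}, and gives an unconditional version of the latter with exponent $0.82$. The codes of Theorem~\ref{thm:main} are constructed in Section~\ref{sec:construction} and decoded in Section~\ref{sec:decoding}. Section~\ref{sec:concrete} explains the number $16$ and compares the results.

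\section{Preliminaries}

Throughout, $q$ is a prime power, $n=q^m-1$ and $\fF=\mathbb{F}_{q^m}$. For a divisor $N$ of $n$, the subgroup of order $N$ of $\fF^*$ is denoted by $\mu_N$. The distance from a real number $x$ to the nearest integer is $\|x\|$.

\subsection{Cyclic codes}
Every function $f:\fF^*\to\fF$ has a unique expression
$$f(x)=\sum_{a\in\Zn}f_ax^a.$$
The \emph{exponents} of $f$ are the $a$ with $f_a\neq0$, and $\wt(f)$ is the number of $x$ with $f(x)\neq 0$. The values of $f$ lie in $\Fq$ if and only if $f_{qa}=f_a^q$ for all $a$. The elements $q^ha$ are the \emph{conjugates} of $a$.

\begin{Definition}
Let $I\subseteq\Zn$ be closed under conjugation. Then $C(I)$ is the space of functions $\fF^*\to\Fq$ all of whose exponents lie in $I$.
\end{Definition}

When $\fF^*$ is listed as the powers of a generator, $C(I)$ is a cyclic code. Its dimension is $|I|$, since a class of $e$ conjugates contributes one free coefficient in $\mathbb{F}_{q^e}$.

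\subsection{Reed-Solomon codes with centred zeros}
\begin{Definition}
List the $N$ residues modulo $N$ in the order $0,1,-1,2,-2,\dots$, and let $\pos_N(a)\in\{1,\dots,N\}$ be the place of $a \bmod N$ in this list.
\end{Definition}

The residues with $\pos_N<d$ are $d-1$ consecutive residues. Moreover
\begin{equation}\label{eq:pos}
0\leq \frac{\pos_N(a)}{N}-2\Big\|\frac aN\Big\|\leq\frac1N,
\end{equation}
and if $a$ is uniformly distributed modulo $N$, then for every $x>0$
\begin{equation}\label{eq:tail}
\Pr[\pos_N(a)<xN]\leq x.
\end{equation}

\begin{Definition}
For $N\mid n$ and $1\leq d\leq N$, let $\RS_N(d)$ be the space of functions $g:\mu_N\to\fF$ of the form $g(\zeta)=\sum g_b\zeta^b$, where $b$ runs over the residues modulo $N$ with $\pos_N(b)\geq d$.
\end{Definition}

The allowed exponents are $N-d+1$ consecutive residues. After multiplication by a fixed power of $\zeta$, these functions become the polynomials of degree at most $N-d$. Hence $\RS_N(d)$ is a generalized Reed-Solomon code with minimum distance $d$. In particular, $e$ errors and $e'$ erasures can be corrected in polynomial time whenever $2e+e'<d$.

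\section{A bound from a sequence of divisors}\label{sec:bound}

Fix a sequence $\bN=(N_1,\dots,N_\ell)$ of divisors of $n$ with $N_\ell=n$.

\begin{Definition}
For $a,b\in\Zn$, write $a\prec b$ if $(\pos_{N_1}(a),\dots,\pos_{N_\ell}(a))$ lexicographically precedes the corresponding vector of $b$. This is a total order because $N_\ell=n$. Let $a^*$ be the least conjugate of $a$ in this order, and put
$$w(a)=\prod_{i=1}^{\ell}\frac{\pos_{N_i}(a)}{N_i}.$$
\end{Definition}

Given $a\in\Zn$ and $f:\fF^*\to\fF$, let $f^{(i)}$ be the sum of the terms $f_bx^b$ such that $b\equiv a$ modulo each of $N_1,\dots,N_i$. Thus $f^{(0)}=f$ and $f^{(\ell)}=f_ax^a$.

\begin{Lemma}\label{lem:coset}
Suppose that no exponent of $f$ precedes $a$. Let $1\leq i\leq\ell$ and $x\in\fF^*$. Then the function $g(\zeta)=f^{(i-1)}(x\zeta)$ on $\mu_{N_i}$ belongs to $\RS_{N_i}(\pos_{N_i}(a))$, and $f^{(i)}(x\zeta)=g_a\zeta^a$ for all $\zeta\in\mu_{N_i}$.
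\end{Lemma}
\begin{proof}
An exponent $b$ of $f^{(i-1)}$ has the same first $i-1$ positions as $a$ and does not precede $a$. Therefore $\pos_{N_i}(b)\geq\pos_{N_i}(a)$, which is the first claim. The terms of $f^{(i-1)}$ that contribute to $g_a$ are those with $b\equiv a \pmod{N_i}$, and these are the terms of $f^{(i)}$.
\end{proof}

\begin{Proposition}\label{prop:weight}
If $a$ is the least exponent of $f\neq0$, then $\wt(f)\geq w(a)\,n$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:coset}, the support of $f^{(i)}$ is a union of cosets of $\mu_{N_i}$, and on each of them $f^{(i-1)}$ is a nonzero word of a code with minimum distance $\pos_{N_i}(a)$. Hence
$$\wt(f^{(i-1)})\geq\frac{\pos_{N_i}(a)}{N_i}\,\wt(f^{(i)}).$$
Multiply these inequalities and use $\wt(f^{(\ell)})=n$.
\end{proof}

\begin{Theorem}\label{thm:distance}
For $\delta>0$ let $I(\bN,\delta)=\{a\in\Zn: w(a^*)\geq\delta\}$. Every nonzero word of the cyclic code $C(I(\bN,\delta))$ has weight at least $\delta n$.
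\end{Theorem}
\begin{proof}
The set $I(\bN,\delta)$ is closed under conjugation, since $a^*$ only depends on the class of $a$. The set of exponents of a codeword is also closed under conjugation, so its least element $a$ satisfies $a=a^*$. Thus $w(a)\geq\delta$, and Proposition~\ref{prop:weight} applies.
\end{proof}

The task is therefore to find $\bN$ such that $w(a^*)$ is large for most $a$.

\section{Some preliminary constructions}\label{sec:preliminary}

The choice $\bN=(n)$ gives a BCH code. In this case $w(a^*)$ is the minimum of $\pos_n(q^ha)/n$ over $m$ values of $h$, and \eqref{eq:tail} shows that the rate is at least $1-m\delta$.

If an earlier divisor already determines which conjugate is the least, then the last stage no longer loses the factor $m$. The codes of \cite{BJ74} can be read in this way, with a prime $p$ as the first divisor and a quadratic residue code on $\mu_p$. We use the square root bound \cite[Section 6.6]{HP03}: if $p$ is an odd prime and $q$ is a nonzero square modulo $p$, then the quadratic residue codes of length $p$ over $\Fq$ have minimum distance at least $\sqrt p$. The hypothesis on primes in \cite{BJ74} can be replaced by the following weaker fact. It follows from the method of Goldfeld \cite{Gol69}, and a proof is given in the appendix.

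\begin{Lemma}\label{lem:primes}
For every $q$ there are infinitely many primes $p$ such that $q$ is a square modulo $p$ and has multiplicative order at least $p^{0.61}$.
\end{Lemma}

\begin{Theorem}\label{thm:qr}
Fix $q$ and $0<\epsilon<1$. For infinitely many $m$ there is a cyclic code over $\Fq$ of length $n=q^m-1$, rate at least $(1-\epsilon)/2-o(1)$ and minimum distance at least $\epsilon n/m^{0.82}$.
\end{Theorem}
\begin{proof}
Take $p$ as in Lemma~\ref{lem:primes} and let $m$ be the order of $q$ modulo $p$. Use the order $\prec$ given by $\bN=(p,n)$, and let
$$I=\{a\in\Zn: a \text{ is a nonzero square modulo } p \text{ and } \pos_n(a^*)\geq\epsilon n\}.$$
This set is closed under conjugation. If $p\nmid a$, the $m$ conjugates of $a$ are distinct modulo $p$. So on each nonzero class modulo $p$ the map $a\mapsto a^*$ is multiplication by a fixed power of $q$, and it maps that class onto a class. An interval of fewer than $\epsilon n$ residues contains at most $\epsilon n/p+1$ elements of a class. Hence
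$$|I|\geq\frac{p-1}{2}\Big(\frac{(1-\epsilon)n}{p}-1\Big),$$
which gives the rate, because $p=o(n)$.

Let $f\in C(I)$ be nonzero with least exponent $a$. No exponent of $f$ has smaller $\pos_p$ than $a$, so every exponent $b$ of $f^{(1)}$ satisfies $b=b^*$. Therefore $f^{(1)}\in\RS_n(\lceil\epsilon n\rceil)$, and its support consists of at least $\epsilon n/p$ cosets of $\mu_p$. On each such coset $x\mu_p$, the function $\zeta\mapsto f(x\zeta)$ is nonzero, takes values in $\Fq$, and has only nonzero squares as exponents. It lies in a quadratic residue code, so its weight is at least $\sqrt p$. Thus $\wt(f)\geq\epsilon n/\sqrt p$, and $\sqrt p\leq m^{1/1.22}\leq m^{0.82}$.
\end{proof}

The quadratic residue code confines this approach to rates below $1/2$. The next construction has no such restriction and needs no information about primes.

\section{Construction of codes based on divisors of $q^j+1$}\label{sec:construction}

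For $j\geq1$ put
$$Q_j=q^{32^{j-1}},\qquad M_j=\frac{Q_j^{16}+1}{\gcd(2,q-1)}.$$

\begin{Lemma}\label{lem:moduli}
The numbers $M_j$ are pairwise coprime, and $M_j$ divides $q^{32^j}-1$. If $b\not\equiv0$ and $q^hb\equiv q^{h'}b \pmod{M_j}$, then $h\equiv h'\pmod{32^j}$.
\end{Lemma}
\begin{proof}
The number $M_j$ is odd; for odd $q$ this holds because $Q_j^{16}\equiv1\pmod 4$. Modulo $M_j$ we have $q^{32^j/2}\equiv-1$. So $M_j$ divides $q^{32^j}-1$, and $q$ has order exactly $32^j$ modulo every prime factor of $M_j$. This gives the coprimality. Under the last hypothesis some prime factor of $M_j$ divides $q^h-q^{h'}$, and the conclusion follows.
\end{proof}

\begin{Definition}\label{def:code}
Let $c>c_0$ and $m=2^rk$ with $r\geq5$. Put $s=\lfloor r/5\rfloor$ and $j_0=\lceil\sqrt s\rceil$, and let
$$\bN=(M_{j_0},M_{j_0+1},\dots,M_s,n),\qquad \delta=\frac{1}{2^{\lfloor cr\rfloor}k},\qquad C=C(I(\bN,\delta)).$$
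\end{Definition}

All entries of $\bN$ divide $n$, because $32^s$ divides $m$. Theorem~\ref{thm:distance} gives $d(C)\geq\delta n\geq n/(2^{cr}k)$. To decide whether $a\in I(\bN,\delta)$, one lists the $m$ conjugates of $a$, picks the least one and computes a product of at most $s+1$ rational numbers. This takes time polynomial in $\log n$. The rest of the section is concerned with the dimension of $C$.

\subsection{The cost of one stage}

The next lemma says that the minimum over $32$ conjugates behaves like the minimum of only $16$ independent uniform variables.

\begin{Lemma}\label{lem:stage}
Let $Q\geq2$ and let $M$ be an integer equal to $Q^{16}+1$ or $(Q^{16}+1)/2$. For $b$ uniformly distributed modulo $M$, put
$$Y=\max_{0\leq e<32}\ \ln\frac{M}{\pos_M(Q^eb)}.$$
Then $Y\geq0$ and $\Pr[Y>y]\leq32\exp(-y)$ for all $y\geq0$. Moreover $\mathbb{E}[Y]\to H_{16}$ as $Q\to\infty$.
\end{Lemma}
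\begin{proof}
Each $Q^eb$ is uniform modulo $M$, so the tail bound follows from \eqref{eq:tail}.

Fix a nonzero vector $(z_0,\dots,z_{15})\in\Z^{16}$. For large $Q$ the integer $\sum z_eQ^e$ is nonzero and of size $O(Q^{15})$, so it is not a multiple of $M$. Then
$$\mathbb{E}\Big[\exp\Big(2\pi i\sum_{e=0}^{15}z_eQ^eb/M\Big)\Big]=0.$$
By Weyl's criterion, $(Q^eb/M)_{0\leq e<16}$ converges in distribution to the uniform law on $(\mathbb{R}/\Z)^{16}$. Since $Q^{16}\equiv-1\pmod M$, we have $\|Q^{e+16}b/M\|=\|Q^eb/M\|$. By \eqref{eq:pos}, $\exp(-Y)$ is therefore within $1/M$ of $\min_{0\leq e<16}2\|Q^eb/M\|$. So it converges in distribution to the minimum of $16$ independent uniform variables on $[0,1]$. The tail bound permits dominated convergence, and
$$\mathbb{E}[Y]=\int_0^1\Pr[\exp(-Y)<x]\,\frac{dx}{x}\ \longrightarrow\ \int_0^1\frac{1-(1-x)^{16}}{x}\,dx=H_{16}.\qedhere$$
\end{proof}

\subsection{Estimating the dimension}

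\begin{Proposition}\label{prop:dimension}
For fixed $c>c_0$, the rate of the code in Definition~\ref{def:code} tends to $1$ as $r\to\infty$, uniformly in $q$ and $k$.
\end{Proposition}
\begin{proof}
Let $a$ be uniform in $\Zn$. We must show that $w(a^*)\geq\delta$ with probability $1-o(1)$. All error terms below are uniform in $q$ and $k$.

By Lemma~\ref{lem:moduli}, the residues $a\bmod M_j$, $j_0\leq j\leq s$, are independent and uniform. Let $\mathcal G$ be the event that none of them is zero. Its complement has probability at most $\sum_{j\geq j_0}1/M_j=o(1)$.

For $j_0<j\leq s+1$, let $h_j$ be the smallest $h\in\{0,\dots,m-1\}$ for which
$$\big(\pos_{M_{j_0}}(q^ha),\dots,\pos_{M_{j-1}}(q^ha)\big)$$
is lexicographically least. It only depends on the residues of $a$ modulo $M_{j_0},\dots,M_{j-1}$. Write $a^*=q^{h^*}a$. The exponent $h^*$ also minimizes this vector, so $q^{h^*}a\equiv q^{h_j}a\pmod{M_{j-1}}$. By Lemma~\ref{lem:moduli},
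\begin{equation}\label{eq:key}
h^*\equiv h_j\pmod{32^{j-1}}\qquad\text{on the event }\mathcal G.
\end{equation}
We now bound the factors of $w(a^*)$.

\medskip\noindent\emph{The first factor.} Modulo $M_{j_0}$, the element $a^*$ equals $q^ha$ for some $0\leq h<32^{j_0}$. By \eqref{eq:tail}, with probability at least $1-1/s$,
\begin{equation}\label{eq:first}
\ln\frac{M_{j_0}}{\pos_{M_{j_0}}(a^*)}\leq j_0\ln32+\ln s.
\end{equation}

\medskip\noindent\emph{The middle factors.} For $j_0<j\leq s$ put $b_j=q^{h_j}a\bmod M_j$. Conditionally on the residues of $a$ modulo $M_{j_0},\dots,M_{j-1}$, the variable $b_j$ is uniform, while all earlier $b_{j'}$ are fixed. Hence the $b_j$ are independent and uniform. Let $Y_j$ be the variable of Lemma~\ref{lem:stage} formed with $Q_j$, $M_j$ and $b_j$. On $\mathcal G$, congruence \eqref{eq:key} shows that $a^*\equiv Q_j^eb_j\pmod{M_j}$ for some $0\leq e<32$, and so
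$$\ln\frac{M_j}{\pos_{M_j}(a^*)}\leq Y_j.$$
The $Y_j$ are independent, and their variances are bounded by an absolute constant. Their means are $H_{16}+o(1)$, because $Q_j\geq2^{32^{j_0}}$. By Chebyshev's inequality, their sum exceeds its mean by more than $s^{2/3}$ with probability $o(1)$. Thus with probability $1-o(1)$
\begin{equation}\label{eq:middle}
\sum_{j=j_0+1}^{s}\ln\frac{M_j}{\pos_{M_j}(a^*)}\leq sH_{16}+o(s).
\end{equation}

\medskip\noindent\emph{The last factor.} Let $P=M_{j_0}\cdots M_s$, a divisor of $n$. We have
$$\log_qP\leq\sum_{j=1}^s\Big(\frac{32^j}{2}+1\Big)\leq0.6\,m.$$
Condition on a value of $a\bmod P$ for which $\mathcal G$ holds. By \eqref{eq:key} with $j=s+1$, the residue of $h^*$ modulo $m$ lies in a fixed set of $m/32^s\leq16k$ values. For each $h$ in this set, $q^ha$ is uniform on a class modulo $P$ in $\Zn$. An interval of fewer than $xn$ residues contains at most $xn/P+1$ of the $n/P$ elements of that class. The conditional probability that $\pos_n(a^*)<xn$ is therefore at most $16k(x+P/n)$. Take $x=1/(ks)$, and note that $kP/n\leq2mq^{-0.4m}=o(1)$. With probability $1-o(1)$ we get
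\begin{equation}\label{eq:last}
\ln\frac{n}{\pos_n(a^*)}\leq\ln k+\ln s.
\end{equation}

Adding \eqref{eq:first}, \eqref{eq:middle} and \eqref{eq:last}, and using $s\leq r/5$, we find that with probability $1-o(1)$
$$\ln\frac1{w(a^*)}\leq\ln k+\frac r5H_{16}+o(r)=\ln k+(c_0+o(1))\,r\ln2.$$
Since $c>c_0$, this is at most $\ln(1/\delta)$ for large $r$.
\end{proof}

\section{Decoding}\label{sec:decoding}

This section applies to every code $C(I(\bN,\delta))$ of Section~\ref{sec:bound} with $\ell\leq n$. The coefficients of the transmitted word are recovered one at a time, in the order $\prec$, by following the proof of Proposition~\ref{prop:weight}.

A \emph{soft word} on a set $X$ is a pair of functions $y:X\to\fF$ and $\alpha:X\to[0,1]$. Its \emph{cost} at $x$ against $g:X\to\fF$ is $1-\alpha(x)$ if $y(x)=g(x)$, and $1+\alpha(x)$ otherwise. Let $D(g)$ be the sum of the costs over $X$.

\begin{Lemma}[Generalized minimum distance decoding \cite{For66}]\label{lem:gmd}
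From a soft word on $\mu_N$ with rational $\alpha$ one can compute in polynomial time $g'\in\RS_N(d)$ and $\beta\in[0,1]$ such that
$$D(g')\geq d(1-\beta)\qquad\text{and}\qquad D(g)\geq d(1+\beta)\ \text{ for all } g\in\RS_N(d),\ g\neq g'.$$
\end{Lemma}
\begin{proof}
Erase the positions with $\alpha(x)\leq\theta$. If $\theta$ is uniform on $[0,1]$, then the number of erasures plus twice the number of remaining disagreements with $g$ has mean $D(g)$. So any codeword with $D(g)<d$ is found by running the errors-and-erasures decoder on the at most $N+1$ erasure patterns that arise. If there is no such codeword, return $g'=0$ and $\beta=0$. Otherwise return such a codeword $g'$ and $\beta=1-D(g')/d$. At a position where $g\neq g'$ the two costs add up to at least $2$. Hence $D(g)+D(g')\geq2d$ for every other codeword $g$, as required.
\end{proof}

\begin{Lemma}\label{lem:coefficient}
Suppose that no exponent of $f:\fF^*\to\fF$ precedes $a$. Then $f_a$ can be computed in polynomial time from $a$ and any function $y$ that differs from $f$ in fewer than $w(a)n/2$ positions.
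\end{Lemma}
\begin{proof}
We construct soft words on $\fF^*$ for $i=0,\dots,\ell$, and write $D_i$ for the total cost of the $i$-th one against $f^{(i)}$. The first is $y$ with $\alpha=1$, so $D_0<w(a)n$.

Let $1\leq i\leq\ell$ and $d=\pos_{N_i}(a)$. For each coset $x\mu_{N_i}$, apply Lemma~\ref{lem:gmd} to the restriction of the previous soft word, and obtain $g'$ and $\beta$. Give the point $x\zeta$ the new value $g'_a\zeta^a$ and the new reliability $\beta$. By Lemma~\ref{lem:coset}, the function $g(\zeta)=f^{(i-1)}(x\zeta)$ lies in $\RS_{N_i}(d)$, and $f^{(i)}(x\zeta)=g_a\zeta^a$. The new cost at each point of the coset is $1-\beta$ if $g'=g$, and at most $1+\beta$ otherwise. In both cases it is at most $D(g)/d$. Summing over all points gives
$$D_i\leq\frac{N_i}{\pos_{N_i}(a)}\,D_{i-1}.$$
Hence $D_\ell\leq D_0/w(a)<n$. In the last stage there is a single coset, and we take $x=1$. If $g'_a\neq f_a$, the last soft word would be wrong at every point, and its cost would be at least $n$. So $g'_a=f_a$. All reliabilities have denominators dividing $\prod_i\pos_{N_i}(a)$, so the computation takes polynomial time.
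\end{proof}

\begin{Theorem}\label{thm:decoding}
The code $C(I(\bN,\delta))$ can be decoded from fewer than $\delta n/2$ errors in deterministic polynomial time.
\end{Theorem}
\begin{proof}
Let $f$ be the transmitted word. Run through $a\in\Zn$ in the order $\prec$, and assume that $f_b$ is known for all $b\prec a$. If $a\notin I(\bN,\delta)$, then $f_a=0$. If $a=q^ha^*$ and $a\neq a^*$, then $f_a=(f_{a^*})^{q^h}$ is known. In the remaining case $w(a)=w(a^*)\geq\delta$. Subtract $\sum_{b\prec a}f_bx^b$ from the received word, and apply Lemma~\ref{lem:coefficient} to $f-\sum_{b\prec a}f_bx^b$.
\end{proof}

Theorem~\ref{thm:distance}, Proposition~\ref{prop:dimension} and Theorem~\ref{thm:decoding} together prove Theorem~\ref{thm:main}.

\section{Some concrete values}\label{sec:concrete}

\subsection{The size of a stage}
The proofs in Section~\ref{sec:construction} also work with $16$ and $32$ replaced by $t$ and $2t$, for any power of two $t\geq 4$ (in the estimate for $P$, the constant $0.6$ becomes $0.7$). A stage then divides the number of candidate conjugates by $2t$, and typically divides the distance by $\exp(H_t)$ on a logarithmic average. The resulting exponents $H_t/\ln(2t)$ are listed in Table~\ref{tab:t}.

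\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$t$ & $4$ & $8$ & $16$ & $32$ & $64$\\ \hline
$H_t/\ln(2t)$ & $1.0019$ & $0.9803$ & $0.9755$ & $0.9759$ & $0.9777$\\ \hline
\end{tabular}
\end{center}
\caption{The exponent obtained from stages of size $2t$.}
\label{tab:t}
\end{table}

We have $H_t=\ln t+\gamma+o(1)$, where $\gamma$ is Euler's constant. The improvement over BCH codes thus comes from the inequality $\gamma<\ln2$. Without the symmetry $b\mapsto-b$, the same computation would give $H_t/\ln t>1$.

\subsection{Remarks and comparisons}
Table~\ref{tab:compare} collects the exponents $c$ for which a distance of order $n/(\log n)^c$ is attained.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Family & Rate & $c$ & Hypothesis\\ \hline
Primitive BCH codes \cite{Ber72} & any below $1$ & $1$ & none\\
Berlekamp and Justesen \cite{BJ74} & below $1/2$ & $1/2$ & of Artin type\\
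Theorem~\ref{thm:qr} & below $1/2$ & $0.82$ & none\\
Theorem~\ref{thm:main} & tending to $1$ & $0.976$ & none\\ \hline
\end{tabular}
\end{center}
\caption{Cyclic codes of positive rate.}
\label{tab:compare}
\end{table}

By Theorem~\ref{thm:main} and \cite{Ber72}, binary BCH codes of any fixed rate are beaten by an unbounded factor at their own lengths $2^m-1$, along every sequence of $m$ whose $2$-adic valuation tends to infinity. The gain is asymptotic. For $m=2^r$ it is of order $m^{0.024}$, and no improvement at practical lengths is claimed. The relative distances guaranteed here still tend to zero, so the question of asymptotically good cyclic codes is left open.

\appendix
\section{Proof of Lemma~\ref{lem:primes}}

Let $B$ be $8$ times the characteristic of $\Fq$. By quadratic reciprocity, $q$ is a square modulo every prime $p\equiv1\pmod B$. Let $\pi(x;v)$ be the number of primes $p\leq x$ with $p\equiv1\pmod v$. We use two standard results \cite{IK04}. By the Bombieri--Vinogradov theorem there is a constant $A$ such that, with $z=\sqrt x/(\ln x)^A$,
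$$\sum_{v\leq Bz}\Big|\pi(x;v)-\frac{\operatorname{li}x}{\varphi(v)}\Big|=O\Big(\frac{x}{\ln^2x}\Big).$$
The Brun--Titchmarsh inequality \cite{MV73} states that $\pi(x;v)\leq 2x/(\varphi(v)\ln(x/v))$ for $v<x$.

Put $X=x/\varphi(B)$ and let $\Lambda$ be the von Mangoldt function. Then
$$\sum_{u\geq 1}\Lambda(u)\,\pi(x;Bu)=\sum_{\substack{p\leq x\\ p\equiv1\ (B)}}\ln\frac{p-1}{B}=(1+o(1))X.$$
By Bombieri--Vinogradov and Mertens' theorem, the terms with $u\leq z$ contribute $(1/2+o(1))X$. The proper prime powers $u>z$ contribute $o(X)$, since $\pi(x;Bu)\leq x/u$. By Brun--Titchmarsh, the primes $u$ with $z<u\leq x^{0.61}$ contribute at most
$$(2+o(1))X\int_{1/2}^{0.61}\frac{d\theta}{1-\theta}=\Big(2\ln\frac{1}{0.78}+o(1)\Big)X<0.498X.$$
For large $x$, the primes $u>x^{0.61}$ therefore contribute at least $0.001X$. Each $p-1\leq x$ has at most one such factor, and it contributes at most $\ln x$. So at least $0.001X/\ln x$ primes $p\leq x$ with $p\equiv1\pmod B$ have a prime $u>x^{0.61}$ dividing $p-1$.

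If $u$ does not divide the order of $q$ modulo such a $p$, then this order is less than $x^{0.39}$, and $p$ divides $\prod_{1\leq e<x^{0.39}}(q^e-1)$. This product has $O(x^{0.78})$ prime factors. Hence the number of the above primes $p$ for which the order is at least $u>p^{0.61}$ tends to infinity with $x$. \qed

\begin{thebibliography}{99}

\bibitem{Ber72}
E.~R. Berlekamp.
Long primitive binary BCH codes have distance $d\sim 2n\ln R^{-1}/\log n$.
{\em IEEE Trans. Information Theory}, 18(3):415--426, 1972.

\bibitem{BJ74}
E.~R. Berlekamp and J.~Justesen.
Some long cyclic linear binary codes are not so bad.
{\em IEEE Trans. Information Theory}, 20(3):351--356, 1974.

\bibitem{BZ74}
E.~L. Blokh and V.~V. Zyablov.
Coding of generalized concatenated codes.
{\em Problems of Information Transmission}, 10(3):218--222, 1974.

\bibitem{EKL17}
S.~Evra, E.~Kowalski, and A.~Lubotzky.
Good cyclic codes and the uncertainty principle.
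{\em L'Enseignement Math\'ematique}, 63:305--332, 2017.

\bibitem{For66}
G.~D. Forney, Jr.
Generalized minimum distance decoding.
{\em IEEE Trans. Information Theory}, 12(2):125--131, 1966.

\bibitem{GH01}
O.~Geil and T.~H{\o}holdt.
On hyperbolic codes.
In {\em AAECC-14}, LNCS 2227, pages 159--171, 2001.

\bibitem{Gol69}
M.~Goldfeld.
On the number of primes $p$ for which $p+a$ has a large prime factor.
{\em Mathematika}, 16:23--27, 1969.

\bibitem{HP03}
W.~C. Huffman and V.~Pless.
{\em Fundamentals of Error-Correcting Codes}.
Cambridge University Press, 2003.

\bibitem{IK04}
H.~Iwaniec and E.~Kowalski.
{\em Analytic Number Theory}.
American Mathematical Society, 2004.

\bibitem{Jen85}
J.~M. Jensen.
The concatenated structure of cyclic and Abelian codes.
{\em IEEE Trans. Information Theory}, 31(6):788--793, 1985.

\bibitem{LW67}
S.~Lin and E.~J. Weldon, Jr.
Long BCH codes are bad.
{\em Information and Control}, 11(4):445--451, 1967.

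\bibitem{MW06}
C.~Mart\'inez-P\'erez and W.~Willems.
Is the class of cyclic codes asymptotically good?
{\em IEEE Trans. Information Theory}, 52(2):696--700, 2006.

\bibitem{Mas64}
J.~L. Massey.
Reversible codes.
{\em Information and Control}, 7(3):369--380, 1964.

\bibitem{MV73}
H.~L. Montgomery and R.~C. Vaughan.
The large sieve.
{\em Mathematika}, 20:119--134, 1973.

\bibitem{SH93}
K.~Saints and C.~Heegard.
On hyperbolic cascaded Reed-Solomon codes.
In {\em AAECC-10}, LNCS 673, pages 291--303, 1993.

\bibitem{SD26}
{\em Binary self-dual cyclic codes with large minimum distance}.
Preprint, arXiv:2612.39411, 2026.

\end{thebibliography}
\end{document}
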